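\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{times}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\dN}{\mathsf{N}}
\newcommand{\dW}{\mathsf{W}}
\newcommand{\dE}{\mathsf{E}}
\newcommand{\dS}{\mathsf{S}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\height}{ht}

\title[Characters and the largest hook lengths]{Characters of symmetric groups\\ and the largest hook lengths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\lambda$ be a Young diagram with $n$ boxes and hook lengths $h_1\geq h_2\geq\cdots$. We show that for an absolute constant $a$ and every permutation $\pi\in S_n$
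$$ \left|\frac{\Tr\rho^\lambda(\pi)}{\Tr\rho^\lambda(e)}\right|\leq \prod_{i=1}^{|\pi|}\frac{a\,h_i}{n}, $$
where $|\pi|$ is $n$ minus the number of cycles of $\pi$. Up to the value of $a$, this is optimal for each individual diagram. The bound extends to all skew diagrams and has a refinement which depends on the cycle type. We also answer a question of F\'eray and \'Sniady: the best constant in their character inequality is $2$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Normalized characters}
Let $\rho^\lambda$ be the irreducible representation of $S_n$ indexed by a Young diagram $\lambda$. We are interested in the size of
$$\chi^\lambda(\pi)=\frac{\Tr\rho^\lambda(\pi)}{\Tr\rho^\lambda(e)}.$$
The \emph{length} $|\pi|$ is the least number of transpositions whose product is $\pi$. We write $r(\lambda)$, $c(\lambda)$ and $\delta(\lambda)$ for the numbers of rows, of columns and of diagonal boxes of $\lambda$. The hook lengths of all boxes, in decreasing order, are denoted by
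$$h_1\geq h_2\geq\cdots\geq h_n.$$

\subsection{Short history of the problem}
Roichman \cite{Roichman} proved a bound for $\chi^\lambda(\pi)$ which is exponential in $|\pi|$. For \emph{balanced} diagrams, those with $r(\lambda),c(\lambda)=O(\sqrt n)$, much more is true: the estimate $(O(1)/\sqrt n)^{|\pi|}$ was obtained by Biane \cite{Biane} for fixed $\pi$ and by Rattan and \'Sniady \cite{RS} for $|\pi|=O(\sqrt n)$. F\'eray and \'Sniady \cite{FS} then showed that for arbitrary $\lambda$ and $\pi$
\begin{equation}
\label{eq:FS}
|\chi^\lambda(\pi)|\leq\left[a\max\left(\frac{r(\lambda)}{n},\frac{c(\lambda)}{n},\frac{|\pi|}{n}\right)\right]^{|\pi|}
\end{equation}
with an absolute constant $a$, and they asked for its best value.

Because of the term $|\pi|/n$, inequality \eqref{eq:FS} deteriorates for long permutations. Moore and Russell conjectured that for balanced diagrams this term is unnecessary \cite[Conjecture 3]{RS}. After partial progress in \cite{T25}, Teyssier \cite{T26} recently proved their conjecture by means of the inequality
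\begin{equation}
\label{eq:teyssier}
|\chi^\lambda(\pi)|\leq\left(\frac{5\,\delta(\lambda)\,h_1^2}{n^2}\right)^{|\pi|}.
\end{equation}

In both \eqref{eq:FS} and \eqref{eq:teyssier} a single long row affects all $|\pi|$ factors, even if it has far fewer than $|\pi|$ boxes. Estimates by a power of the dimension \cite{FL,LS,OTT} do take the whole diagram into account, but they do not recover \eqref{eq:FS} for permutations with many fixed points.

\subsection{The main result}
We shall prove that the correct bound is governed by the $|\pi|$ largest hooks.

\begin{theorem}
\label{theo:main}
There are constants $a,b>0$ such that the following holds for each Young diagram $\lambda$ with $n$ boxes.
\begin{itemize}
\item[(a)] For every $\pi\in S_n$
\begin{equation}
\label{eq:main}
|\chi^\lambda(\pi)|\leq\prod_{i=1}^{|\pi|}\frac{a\,h_i}{n}.
\end{equation}
\item[(b)] For every $0\leq d\leq n-\delta(\lambda)$ there is $\pi\in S_n$ with $d\leq|\pi|<d+h_1$ and
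$$|\chi^\lambda(\pi)|\geq\prod_{i=1}^{|\pi|}\frac{b\,h_i}{n}.$$
\end{itemize}
\end{theorem}

If every $h_i$ in \eqref{eq:main} is replaced by $h_1$, we still get both \eqref{eq:FS} and \eqref{eq:teyssier} up to the constants, since $h_1<r(\lambda)+c(\lambda)$ and $n\leq\delta(\lambda)h_1$. The full statement can be better by a power of $n$ in almost every factor. For example, let $\lambda$ be a square to which a first row of length $n^{9/10}$ has been attached, and let $|\pi|\geq n^{9/10}\log n$. Then \eqref{eq:main} gives $(O(1)/\sqrt n)^{|\pi|}$, while \eqref{eq:teyssier} is trivial and the base in \eqref{eq:FS} is at least of order $n^{-1/10}$, with or without the term $|\pi|/n$.

The character vanishes when $|\pi|>n-\delta(\lambda)$. Part (b) therefore says that \eqref{eq:main} is sharp, for every diagram, at all scales of $|\pi|$ from $h_1$ upwards.

\begin{corollary}
\label{coro:two-sided}
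Uniformly over all $\lambda$ with $n\geq2$ boxes and all integers $d$ with $h_1\log n\leq d\leq n-\delta(\lambda)$,
$$\max_{|\pi|\geq d}|\chi^\lambda(\pi)|=e^{O(d)}\,\frac{h_1\cdots h_d}{n^d}.$$
\end{corollary}

\subsection{Skew diagrams and cycle types}
Diagrams are drawn in the French way. For a skew diagram $D=\lambda/\mu$ with $n$ boxes, let $\chi^D$ be the character of the skew representation of $S_n$ divided by its dimension. The hook length of a box of $D$ is its hook length in $\lambda$. A \emph{line} of $D$ is a non-empty row or column of $D$. Let $\ell(\Box)$ be the length of the longer of the two lines through $\Box\in D$, and let $\ell_1\geq\cdots\geq\ell_n$ be these numbers in decreasing order.

\begin{theorem}
\label{theo:skew}
Let $D$ be a skew diagram with $n$ boxes. Let $k_1,\dots,k_m\geq2$ be the lengths of the non-trivial cycles of $\pi\in S_n$ and let $l=k_1+\cdots+k_m$. If $\varphi$ is a positive function on $[1,\infty)$ such that $\varphi(t)$ and $t/\varphi(t)$ are non-decreasing, then
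\begin{equation}
\label{eq:skew}
|\chi^D(\pi)|\leq 250^{\,l}\ \prod_{i=1}^{l}\frac{\ell_i}{\varphi(\ell_i)}\ \prod_{s=1}^{m}\ \sum_{L}\left(\frac{\varphi(|L|)}{n}\right)^{k_s},
\end{equation}
where $L$ runs over the lines of $D$. Moreover, \eqref{eq:main} holds for $\chi^D$ with $a=10^6$.
\end{theorem}

The choice $\varphi(t)=t$ gives a bound shaped like the formula of Vershik and Kerov \cite{VK}. If all $k_s$ are equal to $k$, then $\varphi(t)=t^{1/k}$ gives $e^{O(l)}(\ell_1\cdots\ell_l/n^l)^{1-1/k}$, an analogue of the Fomin--Lulov bound \cite{FL} in which fixed points are allowed.

The skew case does not follow by bounding each irreducible component separately, because some component has its first row as long as the \emph{number} of columns of $D$. For instance, if the lines of $D$ have bounded length, Theorem \ref{theo:skew} gives $(O(1)/n)^{|\pi|}$.

\subsection{The optimal constant}
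For $|\pi|\leq h_1$ the bounds \eqref{eq:FS} and \eqref{eq:main} differ only in the constants. Here we can be more precise.

\begin{theorem}
\label{theo:two}
Let $\lambda$ be a Young diagram with $n$ boxes.
\begin{itemize}
\item[(a)] If $A=\max\big(r(\lambda),c(\lambda)\big)$ and $\theta=2|\pi|/n\leq1$, then
$$|\chi^\lambda(\pi)|\leq\left[\left(\frac e2\right)^{\theta^2}\left(\frac An+\frac1A\right)\right]^{|\pi|}.$$
\item[(b)] Inequality \eqref{eq:FS} holds with $a=2$ for every $\pi\in S_n$. No smaller constant works for all $\lambda$ and $\pi$.
\end{itemize}
\end{theorem}

For $|\pi|=o(n)$ the base in (a) is asymptotic to $A/n+1/A$. We shall see that rectangles of every aspect ratio approach this value.

\subsection{The main tool: weighted ribbon operators}
Let $F(D)$ be the number of standard tableaux of shape $D$ divided by $|D|!$. Fix $D=\lambda/\mu$ with $n$ boxes, and let $\Y_j$ be the set of Young diagrams $\kappa$ with $\mu\subseteq\kappa\subseteq\lambda$ and $|\kappa/\mu|=j$. For such $\kappa$ and a box $\Box\in\lambda$ which can be added to it we put
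$$\omega(\kappa)=\frac{F(\lambda/\kappa)}{F(\kappa/\mu)},\qquad w(\kappa,\Box)=\frac{\omega(\kappa+\Box)}{\omega(\kappa)}.$$
We call $w(\kappa,\Box)$ the \emph{weight} of the box.

A \emph{ribbon} is a connected skew diagram with no $2\times2$ square; its height $\height$ is its number of rows minus one. Let $U_k\colon\R^{\Y_j}\to\R^{\Y_{j+k}}$ be the matrix with entries
$$U_k(\nu,\kappa)=(-1)^{\height(\nu/\kappa)}\sqrt{\omega(\nu)/\omega(\kappa)}$$
if $\nu/\kappa$ is a ribbon, and zero otherwise. Since $\omega(\lambda)/\omega(\mu)=F(D)^{-2}$, the Murnaghan--Nakayama rule reads
\begin{equation}
\label{eq:MN}
n!\,\chi^D(\pi)=U_{k_m}\cdots U_{k_1}.
\end{equation}
Here $k_1,\dots,k_m$ are the lengths of \emph{all} cycles of $\pi$, in any order. We shall bound the Euclidean operator norms of the factors.

Two of our ingredients appear in Teyssier's paper \cite{T26}: the non-trivial ribbons are placed between two groups of single boxes, and ratios of skew dimensions are compared with those of a rectangle by a correlation inequality. What we add is a comparison inside a small window adapted to each box, which makes the estimate local, and the use of operator norms. The proof of Theorem \ref{theo:two} rests on a factorization of $U_k$ and on a sharp bound for the weights.

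\subsection{Overview of the paper}
Section \ref{sec:operators} deals with the norms of the ribbon operators. The estimates for the weights are collected in Section \ref{sec:technical}. The three theorems are proved in Section \ref{sec:asymptotics}.

\section{Ribbon operators}
\label{sec:operators}

\subsection{The transition measure}
The content of a box is its column number minus its row number. The boxes which can be added to a Young diagram $\kappa$ will be denoted by their contents $x$, and those which can be removed by their contents $y$. Let $H_\kappa=1/F(\kappa)$ be the product of the hook lengths of $\kappa$, and let
$$p_\kappa(x)=\frac{H_\kappa}{H_{\kappa+x}},\qquad q_\kappa(y)=\frac{H_\kappa}{H_{\kappa-y}},\qquad G_\kappa(z)=\frac{\prod_y(z-y)}{\prod_x(z-x)}.$$
Kerov \cite{K93,K00} proved that
$$G_\kappa(z)=\sum_x\frac{p_\kappa(x)}{z-x},\qquad \frac1{G_\kappa(z)}=z-\sum_y\frac{q_\kappa(y)}{z-y},$$
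and that $\sum p_\kappa(x)=1$, $\sum x\,p_\k(x)=0$ and $\sum q_\kappa(y)=|\kappa|$. Evaluating these expansions and the derivative of the first one at the zeros, we obtain
\begin{equation}
\label{eq:orth}
\begin{gathered}
\sum_x\frac{p_\kappa(x)}{x-y}=0,\qquad \sum_y\frac{q_\kappa(y)}{x-y}=x,\\
\sum_x\frac{p_\kappa(x)}{(x-y)(x-y')}=\frac{[y=y']}{q_\kappa(y)}.
\end{gathered}
\end{equation}
We shall also use the rule
\begin{equation}
\label{eq:addbox}
G_{\kappa+x}(z)=G_\kappa(z)\,\frac{(z-x)^2}{(z-x)^2-1}.
\end{equation}

Suppose that $\kappa$ lies in a rectangle $R$ with $r$ rows and $c$ columns. Reflecting $R/\kappa$ in an antidiagonal gives a Young diagram $\bar\kappa$. Then
$$G_\kappa(z)\,G_{\bar\kappa}(z-c+r)=\frac1{(z+r)(z-c)};$$
this is clear for $\kappa=\emptyset$, and by \eqref{eq:addbox} the left-hand side does not depend on $\kappa$. Comparing residues at a box $x\in R$ gives the known identity (cf.\ \cite{Stanley})
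\begin{equation}
\label{eq:rectangle}
\frac{F\big(R/(\kappa+x)\big)}{F(R/\kappa)}=q_{\bar\kappa}(x-c+r)=p_\kappa(x)\,(r+x)(c-x).
\end{equation}

\subsection{Single boxes}
Let $D=\lambda/\mu$ be arbitrary. For $\kappa\in\Y_j$ and $\nu\in\Y_{j+1}$ the branching rule gives
\begin{equation}
\label{eq:branching}
\sum_{\Box}\frac{F\big(\lambda/(\kappa+\Box)\big)}{F(\lambda/\kappa)}=n-j,\qquad
\sum_{\Box}\frac{F\big((\nu-\Box)/\mu\big)}{F(\nu/\mu)}=j+1.
\end{equation}
For $\nu=\kappa+\Box$, the number $U_1(\nu,\kappa)^2$ is the product of the corresponding terms of these two sums. Hence, by the Cauchy--Schwarz inequality,
\begin{equation}
\label{eq:U1}
\|U_1\|\leq\sqrt{(j+1)(n-j)}\qquad\text{on }\R^{\Y_j}.
\end{equation}

\subsection{Factorization of the ribbon operators}
In this subsection $\mu=\emptyset$. We set $w(\kappa,x)=0$ when $\kappa+x\not\subseteq\lambda$, so that the first identity in \eqref{eq:branching} becomes
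\begin{equation}
\label{eq:mean}
\sum_x p_\kappa(x)\,w(\kappa,x)=n-|\kappa|.
\end{equation}

\begin{proposition}
\label{prop:factorization}
Assume that all weights are at most $B^2$. List the cycle lengths of $\pi\neq e$ in any order. Let $\I$ be the set of those $i\in\{1,\dots,n\}$ which are not partial sums of the list, so that $|\I|=|\pi|$, and let $J=\max\I$. Then
$$\chi^\lambda(\pi)^2\leq\left(1-\frac{n-J}{B^2}\right)\prod_{i\in\I}\frac{B^2}{i(n-i)}.$$
\end{proposition}

\begin{proof}
By an \emph{edge} we mean a pair $(\kappa,x)$ with $\kappa+x\subseteq\lambda$. For a function $\psi$ on diagrams and a function $\phi$ on edges we define
\begin{align*}
(I\psi)(\kappa,x)&=\sqrt{p_\kappa(x)}\,\psi(\kappa),\\
(V\phi)(\kappa,x)&=\sqrt{w(\kappa,x)}\,\phi(\kappa,x),\\
(T\phi)(\kappa,x)&=\sum_y\frac{\sqrt{p_\kappa(x)\,q_\kappa(y)}}{x-y}\,\phi(\kappa-y,y),\\
(O\phi)(\kappa)&=\sum_y\sqrt{q_\kappa(y)}\,\phi(\kappa-y,y).
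\end{align*}
Since $p_\kappa(x)\,q_{\kappa+x}(x)=1$, the $(\nu,\kappa)$ entry of $O(VT)^{k-1}VI$ equals
$$\sqrt{\frac{\omega(\nu)}{\omega(\kappa)}}\ \sum\ \prod_{i=1}^{k-1}\frac1{x_{i+1}-x_i}.$$
The sum runs over the standard tableaux of shape $\nu/\kappa$, and $x_i$ is the content of the box containing $i$. By Greene's identity \cite{Greene}, this sum is $(-1)^{\height(\nu/\kappa)}$ if $\nu/\kappa$ is a ribbon and zero otherwise. Thus
$$U_k=O(VT)^{k-1}VI.$$

The operator $T$ has one block for each $\kappa$. If we allow all addable boxes $x$, including those outside $\lambda$, then by \eqref{eq:orth} this block is an isometry with range orthogonal to the unit vector $\sqrt{p_\kappa}$. In particular $\|VT\|\leq B$. By \eqref{eq:mean} we have $\|VI\|=\sqrt{n-j}$ on $\R^{\Y_j}$, and $\|O\|=\sqrt{j+k}$ on the edges ending in $\Y_{j+k}$. If $0=n_0<\dots<n_m=n$ are the partial sums, then the product of these bounds over all factors of \eqref{eq:MN} is
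$$B^{|\pi|}\prod_{s=1}^m\sqrt{n_s(n-n_{s-1})}=n!\prod_{i\in\I}\frac{B}{\sqrt{i(n-i)}}.$$

It remains to improve the estimate of the last factor $VT$. It is followed by $U_1^{\,n-J-1}O$, which is the scalar product with some function $v$ on the edges leaving $\Y_J$. The entry of $U_1^{\,n-J-1}$ at $\nu$ is proportional to $F(\lambda/\nu)/\sqrt{\omega(\nu)}=\sqrt{\omega(\nu)}/H_\nu$. It follows that
$$v(\kappa,x)=C_\kappa\sqrt{p_\kappa(x)\,w(\kappa,x)}$$
for some numbers $C_\kappa$, and $\|v\|^2=(n-J)\sum C_\kappa^2$. The adjoint of the block of $T$ annihilates $\sqrt{p_\kappa}$. So by \eqref{eq:mean}
\begin{align*}
\|T^*Vv\|^2&\leq\sum_\kappa C_\kappa^2\Big(\sum_xp_\kappa(x)\,w(\kappa,x)^2-(n-J)^2\Big)\\
&\leq\big(B^2-(n-J)\big)\,\|v\|^2 .
\end{align*}
Therefore one factor $B^2$ may be replaced by $B^2-(n-J)$.
\end{proof}

\section{Technical estimates}
\label{sec:technical}

\subsection{A local estimate for the weights}
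We return to an arbitrary skew diagram $D=\lambda/\mu$. For any two skew diagrams
\begin{equation}
\label{eq:LPP}
F(\alpha/\beta)\,F(\alpha'/\beta')\leq F\big((\alpha\cup\alpha')/(\beta\cup\beta')\big)\,F\big((\alpha\cap\alpha')/(\beta\cap\beta')\big).
\end{equation}
This inequality is \cite[Corollary 3.3]{CP}; it is also a specialization of a Schur positivity theorem from \cite{LPP}.

Let $\mu\subseteq\kappa\subset\kappa+\Box\subseteq\lambda$. The boundary of $\kappa$ is a lattice path with unit steps down and to the right, and it passes through the south-west corner of $\Box$. For $s,t\geq1$ let $P$ be the point of the path $s$ steps before this corner and $Q$ the point $t$ steps after it. Let $\Box_P$ be the box with north-west corner $P$ and $\Box_Q$ the box with south-east corner $Q$. For $s=t=1$ both coincide with $\Box$.

Assume that $\Box_P,\Box_Q\in D$. Let $\dN$ and $\dW$ be the numbers of boxes of $D$ due north and due west of $\Box_P$. Let $\dE$ and $\dS$ be the numbers of boxes of $D$ due east and due south of $\Box_Q$.

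\begin{lemma}
\label{lem:window}
With this notation
$$w(\kappa,\Box)\leq\frac{(s+\dN)(s+\dW)}{s}\cdot\frac{(t+\dE)(t+\dS)}{t}.$$
\end{lemma}

\begin{proof}
Write $P=(i_P,j_P)$ and $Q=(i_Q,j_Q)$. The part of $\kappa$ lying to the right of $P$ and above $Q$ is a translate of a Young diagram $\nu$, whose boundary is the path from $P$ to $Q$. We regard $\Box$ also as an addable box of $\nu$.

Inside a large square, let $\kappa'$ be the union of $\kappa$ with all boxes lying to the left of $P$ or below $Q$. Let $\lambda'=\kappa'\cup R$, where
$$R=[i_P,\,i_Q+\dE]\times[j_Q,\,j_P+\dN].$$
Then $\lambda\subseteq\lambda'$, and $\lambda'/\kappa'$ is the complement of $\nu$ in $R$. We apply \eqref{eq:LPP} to $\lambda/(\kappa+\Box)$ and $\lambda'/\kappa'$, and then use \eqref{eq:rectangle}:
\begin{equation}
\label{eq:upper-half}
\frac{F\big(\lambda/(\kappa+\Box)\big)}{F(\lambda/\kappa)}\leq\frac{F\big(\lambda'/(\kappa'+\Box)\big)}{F(\lambda'/\kappa')}=p_\nu(\Box)\,(s+\dN)(t+\dE).
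\end{equation}

Next let $\kappa''=\kappa\cap\big([0,i_Q]\times[0,j_P]\big)$. Let $\mu''$ consist of the boxes of $\kappa''$ lying to the left of the abscissa $i_P-\dW$ or below the ordinate $j_Q-\dS$. Then $\mu''\subseteq\mu$. The shape $\kappa''/\mu''$ is a translate of the Young diagram obtained from $\nu$ by attaching $\dW$ full columns on the left and $\dS$ full rows at the bottom. The new boxes in the row of $\Box$ have hook lengths $s,\dots,s+\dW-1$, and those in its column have hook lengths $t,\dots,t+\dS-1$. Adding $\Box$ increases each of them by one. Hence \eqref{eq:LPP}, applied to $\kappa/\mu$ and $(\kappa''+\Box)/\mu''$, gives
\begin{equation}
\label{eq:lower-half}
\frac{F(\kappa/\mu)}{F\big((\kappa+\Box)/\mu\big)}\leq\frac{F(\kappa''/\mu'')}{F\big((\kappa''+\Box)/\mu''\big)}=\frac1{p_\nu(\Box)}\cdot\frac{s+\dW}{s}\cdot\frac{t+\dS}{t}.
\end{equation}
The factor $p_\nu(\Box)$ cancels in the product of \eqref{eq:upper-half} and \eqref{eq:lower-half}.
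\end{proof}

For a row $L$ of $D$ let $L^*$ be the largest number $\tau$ with the following property: in some interval of consecutive rows containing $L$, at least half of the rows have length at least $\tau$. For a column we define $L^*$ in the same way. Clearly $L^*\geq|L|$. Let $\ell^*(\Box)$ be the larger of the values $L^*$ for the two lines through $\Box$.

\begin{proposition}
\label{prop:local}
For all $\kappa$ and $\Box$ as above, $\sqrt{w(\kappa,\Box)}\leq4\,\ell^*(\Box)$.
\end{proposition}

\begin{proof}
By the symmetry between rows and columns, it suffices to find $t$ with $\Box_Q\in D$ and $(t+\dE)(t+\dS)/t\leq4\ell^*(\Box)$.

Start with $t=1$ and increase $t$ as long as $\min(\dE,\dS)>t$. At each step $\Box_Q$ moves by one unit to the right or down, so it stays in $D$, and neither $\dE$ nor $\dS$ drops by more than one. When we stop,
$$t-1\leq\min(\dE,\dS)\leq t.$$
Suppose that $\dS\leq\dE$; in the other case use columns instead of rows. Then
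$$\frac{(t+\dE)(t+\dS)}{t}\leq2(t+\dE)\leq4(\dE+1).$$
The rectangle with $\dS+1$ rows, $\dE+1$ columns and north-west box $\Box_Q$ is contained in $D$, because its south-west and north-east boxes are. Consider the interval from the row of $\Box$ down to the bottom row of this rectangle. It consists of $\dS+1\geq t$ rows of length at least $\dE+1$ and of at most $t-1$ other rows. Thus $\dE+1\leq\ell^*(\Box)$.
\end{proof}

\subsection{Estimates for the lengths of the lines}
We now compare $\ell^*$ with $\ell$, and $\ell$ with the hook lengths. The first step is the usual proof of the Hardy--Littlewood maximal inequality.

\begin{lemma}
\label{lem:maximal}
Let $g$ be a non-negative, non-decreasing function. Then
\begin{equation}
\label{eq:maximal}
\sum_Lg(L^*)\leq3\sum_Lg(|L|).
\end{equation}
If $\ell_1^*\geq\dots\geq\ell_n^*$ are the values of $\ell^*$ in decreasing order, then for every $l\leq n$
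\begin{equation}
\label{eq:maximal-product}
\ell_1^*\cdots\ell_l^*\leq e^{6l/e}\,\ell_1\cdots\ell_l.
\end{equation}
\end{lemma}

\begin{proof}
Fix $\tau\geq1$ and call a row \emph{long} if its length is at least $\tau$. The rows with $L^*\geq\tau$ are covered by intervals in each of which at least half of the rows are long. In a minimal subcover every row belongs to at most two intervals. So the covered rows which are not long are at most twice as numerous as the long ones. The same holds for columns. This proves \eqref{eq:maximal} for the indicator function of $[\tau,\infty)$, and therefore for every $g$.

Now let $\tau=\ell_l$ and $\log^+=\max(\log,0)$. Then
$$\sum_{i\leq l}\log\frac{\ell_i^*}{\ell_i}\leq\sum_{\Box\in D}\left(\log^+\frac{\ell^*(\Box)}{\tau}-\log^+\frac{\ell(\Box)}{\tau}\right).$$
The term of $\Box$ vanishes unless $\ell^*(\Box)=L^*>\tau$ for a line $L$ through $\Box$, and in that case it is at most $\log(L^*/|L|)$. Hence the right-hand side is at most
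$$\sum_{L^*>\tau}|L|\log\frac{L^*}{|L|}\leq\frac1e\sum_{L^*>\tau}L^*\leq\frac3e\sum_{|L|>\tau}|L|\leq\frac{6l}e.$$
In the last step we used that the lines longer than $\tau$ cover fewer than $l$ boxes, each of them at most twice.
\end{proof}

\begin{lemma}
\label{lem:hooks}
For every $d\leq n$ we have $\ell_1\cdots\ell_d\leq e^{2d}\,h_1\cdots h_d$.
\end{lemma}

\begin{proof}
Go through the lines in the order of decreasing length, reading each from its left or bottom end, and stop as soon as $d$ different boxes have been seen. A box is first met in a line of length $\ell(\Box)$, so the values of $\ell$ on these $d$ boxes are $\ell_1,\dots,\ell_d$.

The $i$-th box of a line $L$ has hook length at least $|L|+1-i$. If $m_L$ boxes of $L$ are read, then the product of $\ell(\Box)/h(\Box)$ over the boxes first met in $L$ is at most
$$\prod_{i=1}^{m_L}\frac{|L|}{|L|+1-i}\leq e^{m_L}.$$
Since $\sum m_L\leq2d$, the lemma follows.
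\end{proof}

\subsection{A sharp estimate for the weights}
From now until the end of this section $\mu=\emptyset$, and $\lambda$ is contained in the square $A\times A$. For $\kappa\subseteq\lambda$ let $\bar\kappa$ be the reflected complement of $\kappa$ in this square; the reflection preserves contents. Let $Z_\kappa\subseteq[-A,A]$ be the set of contents of the addable boxes of $\bar\kappa$. For $z\in Z_\kappa$ we define
$$u_\kappa(z)=z+\sum_x\frac{p_\kappa(x)\,w(\kappa,x)}{x-z}.$$

\begin{lemma}
\label{lem:monotone}
The function $u_\kappa$ is non-decreasing on $Z_\kappa$.
\end{lemma}

\begin{proof}
We use induction on $N=|\lambda/\kappa|$. For $N=0$ we have $u_\kappa(z)=z$. For $N\geq1$ let $x_i$ be the content of the box containing $i$ in a uniformly random standard tableau of shape $\lambda/\kappa$. Then
$$u_\kappa(z)=z+N\,\E\frac1{x_1-z}.$$
By \eqref{eq:addbox} we have $Z_{\kappa+x_1}=(Z_\kappa\setminus\{x_1\pm1\})\cup\{x_1\}$, and the numbers $z$, $x_1$, $x_2$ are distinct.

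Write $\xi_i=x_i-z$ and $u'=u_{\kappa+x_1}$. We claim that
\begin{equation}
\label{eq:recursion}
u_\kappa(z)=\E\Big[u'(x_1)+\big(1-\xi_1^{-2}\big)\big(u'(z)-u'(x_1)\big)\Big],
\end{equation}
where the second term is zero if $\xi_1=\pm1$. For $N=1$ this is immediate. For $N\geq2$ the right-hand side minus the left-hand side equals
$$(N-1)\,\E\left[\frac{1-\xi_1^{-2}}{\xi_2}+\frac{\xi_1^{-2}}{\xi_2-\xi_1}-\frac1{\xi_1}\right]
=(N-1)\,\E\,\frac{1-(\xi_2-\xi_1)^2}{\xi_1\xi_2(\xi_2-\xi_1)}.$$
The last fraction vanishes if the first two boxes are adjacent. Otherwise the entries $1$ and $2$ can be exchanged, which reverses its sign. This proves \eqref{eq:recursion}.

Fix $x_1$. For $z>x_1$ the two factors $1-\xi_1^{-2}$ and $u'(z)-u'(x_1)$ are non-negative and non-decreasing in $z$, by the inductive hypothesis. The situation for $z<x_1$ is symmetric. Hence the bracket in \eqref{eq:recursion} is non-decreasing in $z$.
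\end{proof}

\begin{proposition}
\label{prop:sharp}
For every $\kappa+x\subseteq\lambda$
$$w(\kappa,x)\leq\big(A-|x|\big)\left(|x|+\frac nA\right)\leq\frac14\left(A+\frac nA\right)^2.$$
\end{proposition}

\begin{proof}
Write $\bar p=p_{\bar\kappa}$ and $\bar q=q_{\bar\kappa}$. For a removable box $y$ of $\bar\kappa$ let
$$\varepsilon(y)=1-\frac{w(\kappa,y)}{A^2-y^2}.$$
By \eqref{eq:rectangle} we have $p_\kappa(y)\,w(\kappa,y)=\bar q(y)\big(1-\varepsilon(y)\big)$. Together with \eqref{eq:orth} for $\bar\kappa$ and with \eqref{eq:mean}, this gives
$$u_\kappa(z)=\sum_y\frac{\bar q(y)\,\varepsilon(y)}{z-y},\qquad\sum_y\bar q(y)\,\varepsilon(y)=A^2-n.$$
By Lemma \ref{lem:monotone} there is a constant $u_0$ such that the numbers
$$m_z=\bar p(z)\,\frac{u_\kappa(z)-u_0}{z-x},\qquad z\in Z_\kappa,$$
are all non-negative. Using \eqref{eq:orth} once more, as well as $\sum\bar p(z)=1$ and $\sum z\,\bar p(z)=0$, we find
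$$\sum_zm_z=\varepsilon(x),\qquad\sum_zm_z\,z(z-x)=A^2-n.$$
Since $z(z-x)\leq A(A+|x|)$, it follows that
$$\varepsilon(x)\geq\frac{A^2-n}{A(A+|x|)}.$$
This is the first inequality. The second is the inequality between the geometric and arithmetic means.
\end{proof}

\section{Asymptotics of characters}
\label{sec:asymptotics}

\subsection{Upper bounds: proof of Theorems \ref{theo:skew} and \ref{theo:main}(a)}

\begin{proof}[Proof of Theorem \ref{theo:skew}]
We may assume that $\pi\neq e$. In \eqref{eq:MN} we take first $j=\lfloor(n-l)/2\rfloor$ fixed points, then the non-trivial cycles, and then the remaining fixed points. We expand the product as a sum over ribbon tableaux and take absolute values.

By Proposition \ref{prop:local}, the entry of a ribbon $R$ is at most $\prod_{\Box\in R}4\ell^*(\Box)$. From each of the $l$ boxes of the non-trivial ribbons we extract the factor $\ell^*(\Box)/\varphi(\ell^*(\Box))$. These boxes are distinct. By the monotonicity assumptions, the inequality $\ell_i^*\geq\ell_i$ and \eqref{eq:maximal-product}, the product of the extracted factors is at most
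$$K=e^{6l/e}\prod_{i=1}^l\frac{\ell_i}{\varphi(\ell_i)}.$$
Therefore
$$n!\,|\chi^D(\pi)|\leq K\cdot U_1^{\,n-l-j}\,M_{k_m}\cdots M_{k_1}\,U_1^{\,j},$$
where $M_k$ is the matrix in which a ribbon $R$ has the entry $\prod_{\Box\in R}4\varphi(\ell^*(\Box))$.

This entry is at most $4^k\varphi(L^*)^k$ for some line $L$ which meets $R$. A $k$-ribbon which can be added to a given diagram is determined by its top row, and one which can be removed is determined by its bottom row. So at most $k$ ribbons of either kind meet a given row, and likewise a given column. By \eqref{eq:maximal}, for $k\geq2$ all row sums and column sums of $M_k$ are at most
$$k\,4^k\sum_L\varphi(L^*)^k\leq3k\,4^k\sum_L\varphi(|L|)^k\leq10^k\sum_L\varphi(|L|)^k.$$
The same bound then holds for $\|M_k\|$.

By \eqref{eq:U1}, the factors $U_1$ contribute at most the product of the numbers $\sqrt{i(n+1-i)}$ over $i\in\{1,\dots,n\}\setminus\{j+1,\dots,j+l\}$. The product of all $n$ such numbers is $n!$, and the omitted ones are the $l$ largest. So this contribution is at most
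$$n!/(n!)^{l/n}\leq n!\,(e/n)^l.$$
Since $10\,e^{1+6/e}<250$, we obtain \eqref{eq:skew}.

Now let $d=|\pi|=l-m$ and choose $\varphi(t)=\min(t,\ell_d)$. The lengths of all lines add up to $2n$, hence
$$\sum_L\varphi(|L|)^k\leq2n\,\ell_d^{\,k-1},\qquad\prod_{i=1}^l\frac{\ell_i}{\varphi(\ell_i)}=\prod_{i=1}^d\frac{\ell_i}{\ell_d}.$$
Thus \eqref{eq:skew} and Lemma \ref{lem:hooks} give
$$|\chi^D(\pi)|\leq250^{\,l}\,2^m\prod_{i=1}^d\frac{\ell_i}{n}\leq\prod_{i=1}^d\frac{2\cdot250^2e^2\,h_i}{n},$$
because $l\leq2d$ and $m\leq d$. Finally, $2\cdot250^2e^2<10^6$.
\end{proof}

Theorem \ref{theo:main}(a) is the special case $\mu=\emptyset$.

\subsection{Lower bounds}

\begin{proof}[Proof of Theorem \ref{theo:main}(b)]
Let $\eta_1>\dots>\eta_\delta$ be the hook lengths of the diagonal boxes, where $\delta=\delta(\lambda)$. Let $\pi_j$ have cycles of lengths $\eta_1,\dots,\eta_j$ and fix all other points. The lengths $|\pi_j|$ grow from $|\pi_0|=0$ to $|\pi_\delta|=n-\delta$ in steps smaller than $h_1$. It is therefore enough to prove the inequality for $\pi=\pi_j$, with $j\geq1$ and $n\geq2$.

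Let $X$ be the union of the hooks of the first $j$ diagonal boxes, and let $l=|X|=|\pi_j|+j$. The only removable ribbon of length $\eta_1$ is the whole rim, and its removal has the same effect as deleting the first diagonal hook. Applying this $j$ times in the Murnaghan--Nakayama rule and using the hook length formula, we get
$$|\chi^\lambda(\pi_j)|=\frac{\prod_{\Box\in X}h(\Box)}{n(n-1)\cdots(n-l+1)}.$$

A diagonal hook with arm $\alpha$, leg $\beta$ and length $\eta$ contributes at least $\eta\,\alpha!\,\beta!\geq(\eta/2e)^\eta$ to the numerator. On the other hand, each box of the $i$-th diagonal hook has hook length at most $\eta_i$, so that $h_1\cdots h_l\leq\prod_{i\leq j}\eta_i^{\eta_i}$. Hence
$$|\chi^\lambda(\pi_j)|\geq\prod_{i=1}^l\frac{h_i}{2en}\geq(2en)^{-j}\prod_{i=1}^{|\pi_j|}\frac{h_i}{2en}.$$
The mean of $\eta_1,\dots,\eta_j$ is at least $n/\delta\geq\sqrt n$, so $|\pi_j|\geq j(\sqrt n-1)$. It remains to note that $(2en)^{1/(\sqrt n-1)}$ is bounded for $n\geq2$.
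\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:two-sided}]
If $ah_d/n\leq1$, the right-hand side of \eqref{eq:main} is non-increasing in $|\pi|$ for $|\pi|\geq d$. Otherwise its value at $|\pi|=d$ exceeds $1$. In both cases we get the upper bound. For the lower bound use Theorem \ref{theo:main}(b). It has fewer than $h_1$ additional factors, each at least $b/n$, and $h_1\log n\leq d$.
\end{proof}

\subsection{The optimal constant: proof of Theorem \ref{theo:two}}
Let $d=|\pi|$ with $1\leq d\leq n/2$, and let $A\geq r(\lambda),c(\lambda)$ be an integer. By Proposition \ref{prop:sharp} we may apply Proposition \ref{prop:factorization} with $B=\frac12(A+n/A)\leq A$. We first choose the order of the cycles.

\begin{lemma}
\label{lem:order}
The cycles can be ordered in such a way that $n-J\geq\lceil n/2\rceil-d+1$ and
$$\prod_{i\in\I}\frac{4i(n-i)}{n^2}\geq\prod_{s=1}^d\left(1-\frac{(2s-1)^2}{n^2}\right)\geq\left(\frac2e\right)^{2d\theta^2},\qquad\theta=\frac{2d}n.$$
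The second inequality holds for all real $n\geq2d$.
\end{lemma}

\begin{proof}
Put the non-trivial cycles next to each other. Then the gaps in $\I=\{i_1<\dots<i_d\}$ are equal to $1$ or $2$. By moving fixed points we can realize every translate of $\I$ inside $\{1,\dots,n-1\}$.

Let $i_s'=\lfloor n/2\rfloor-d-1+2s$. Choose $s_0$ with $|i'_{s_0}-n/2|\leq1$, and translate $\I$ so that $i_{s_0}=i'_{s_0}$. For $s\neq s_0$ the point $i_s$ then lies between $n/2$ and $i_s'$. This gives the bound on $J$, and we may replace $i_s$ by $i'_s$ in the product.

Note that $4i(n-i)/n^2=1-(2i-n)^2/n^2$. For odd $n$ the numbers $|2i_s'-n|$ are $1,3,\dots,2d-1$. For even $n$ the same is true of the numbers $|2i_s'-n+1|$, and also of the numbers $|2i_s'-n-1|$. In both cases the first inequality follows, the latter by concavity of $\log(1-t^2)$. By the same concavity, the logarithm of the middle product is at least
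\begin{displaymath}
\frac n2\int_0^\theta\log(1-t^2)\,dt=-d\sum_{i\geq1}\frac{\theta^{2i}}{i(2i+1)}\geq-2d\,\theta^2\log\frac e2.\qedhere
\end{displaymath}
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:two}]
Part (a) follows from Proposition \ref{prop:factorization} and Lemma \ref{lem:order}, since $2B/n=A/n+1/A$.

For part (b) let $A=\max\big(r(\lambda),c(\lambda),d\big)$. We have to show that $|\chi^\lambda(\pi)|\leq(2A/n)^d$. We may assume that $d\geq1$ and $2A<n\leq A^2$; in particular $A\geq3$.

Suppose that $A=3$. Then $\pi$ is conjugate to an element of $S_7$, and the restriction of $\rho^\lambda$ to $S_7$ contains only $(3,3,1)$ and its conjugate. The character of $(3,3,1)$ has dimension $21$. On the cycle types $(2)$, $(2,2)$, $(3)$, $(2,2,2)$, $(3,2)$, $(4)$ its values are $1,1,-3,-3,1,-1$. Thus $|\chi^\lambda(\pi)|\leq1/7<(2/3)^3\leq(2A/n)^d$.

Now let $A\geq4$. Put $\varrho=B/A=\frac12(1+n/A^2)$ and
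$$\Pi_d(n)=\prod_{s=1}^d\frac{1-(2s-1)^2/n^2}{\varrho^2},\qquad\gamma(n)=1-\frac{\lceil n/2\rceil-A+1}{A^2}<1.$$
Proposition \ref{prop:factorization} and Lemma \ref{lem:order} give
$$\chi^\lambda(\pi)^2\leq\left(\frac{2A}n\right)^{2d}\frac{\gamma(n)}{\Pi_d(n)}.$$
The factors of $\Pi_d$ decrease with $s$, so $\Pi_d\geq\min(1,\Pi_A)$. It suffices to prove that $\Pi_A(n)\geq\gamma(n)$. For real $n\in[2A,A^2]$ the function $\log\Pi_A$ is concave in $\log n$. So on every subinterval $\Pi_A$ attains its minimum at an endpoint.

For $A=4$ we compute $\Pi_4(8)>1.2$, $\Pi_4(14)>1.04$ and $\Pi_4(16)>0.7$. Since $\gamma(15)=\gamma(16)=11/16$, this case is done.

For $A\geq5$ let $n_1=14A/3-2$. By Lemma \ref{lem:order} we have $\Pi_A(n)\geq1$ whenever $(2/e)^{\theta^2}\geq\varrho$, where $\theta=2A/n$. This condition holds at $n=2A$, where $\varrho\leq0.7<2/e$. It also holds at $n=n_1$, where $\theta\leq15/32$ and $\varrho<0.93<(2/e)^{(15/32)^2}$. Hence $\Pi_A\geq1$ on $[2A,n_1]$. Furthermore
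$$\Pi_A(A^2)\geq1-\sum_{s=1}^A\frac{(2s-1)^2}{A^4}\geq1-\frac4{3A}.$$
So for $n\in[n_1,A^2]$ we get $\Pi_A(n)\geq1-\frac4{3A}\geq\gamma(n)$, as required.

Finally, for $\lambda=(2,2)$ and $\pi=(12)(34)$ inequality \eqref{eq:FS} reads $1\leq(a/2)^2$. So the constant $2$ cannot be lowered.
\end{proof}

\subsection{Concluding remarks}
The optimality of the constant $2$ is not an effect of small diagrams. Fix integers $1\leq r\leq c$, let $\lambda$ be the rectangle with $Nr$ rows and $Nc$ columns, and let $\pi$ be a $k$-cycle. By Biane's theorem \cite{Biane},
$$\lim_{N\to\infty}\frac{n^k\,\chi^\lambda(\pi)}{N^{k+1}}=R_{k+1},$$
where the free cumulants $R_i$ are defined as follows: $t^{-1}\big(1+\sum R_it^i\big)$ is the inverse function of
$$G(z)=\frac{z-c+r}{(z+r)(z-c)}.$$
This inverse solves a quadratic equation with discriminant $1-2(c-r)t+(r+c)^2t^2$, whose two zeros are simple and have modulus $1/(r+c)$. Therefore $\limsup|R_{k+1}|^{1/(k-1)}=r+c$. Since $A/n+1/A=N(r+c)/n$, the base $A/n+1/A$ in Theorem \ref{theo:two}(a) cannot be reduced by a constant factor for any aspect ratio. The case $r=c$ shows that $a=2$ remains optimal in \eqref{eq:FS} for arbitrarily large $n$.

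We have not determined the best constant in \eqref{eq:main}, and the value $10^6$ was not optimized. A one-row diagram and a full cycle show that this constant is at least $e$. We do not know whether $a=e$ is admissible.

\begin{thebibliography}{OTTT25}

\bibitem[Bia98]{Biane}
P.~Biane, \emph{Representations of symmetric groups and free probability}, Adv. Math. \textbf{138} (1998), 126--181.

\bibitem[CP23]{CP}
S.~H. Chan and I.~Pak, \emph{Multivariate correlation inequalities for $P$-partitions}, Pacific J. Math. \textbf{323} (2023), 223--252.

\bibitem[FL95]{FL}
S.~Fomin and N.~Lulov, \emph{On the number of rim hook tableaux}, Zap. Nauchn. Sem. POMI \textbf{223} (1995), 219--226.

\bibitem[F\'S11]{FS}
V.~F\'eray and P.~\'Sniady, \emph{Asymptotics of characters of symmetric groups related to Stanley character formula}, Ann. of Math. (2) \textbf{173} (2011), 887--906.

\bibitem[Gre92]{Greene}
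C.~Greene, \emph{A rational-function identity related to the Murnaghan--Nakayama formula for the characters of $S_n$}, J. Algebraic Combin. \textbf{1} (1992), 235--255.

\bibitem[Ker93]{K93}
S.~V. Kerov, \emph{Transition probabilities of continual Young diagrams and the Markov moment problem}, Funct. Anal. Appl. \textbf{27} (1993), 104--117.

\bibitem[Ker00]{K00}
S.~V. Kerov, \emph{Anisotropic Young diagrams and Jack symmetric functions}, Funct. Anal. Appl. \textbf{34} (2000), 41--51.

\bibitem[LPP07]{LPP}
T.~Lam, A.~Postnikov and P.~Pylyavskyy, \emph{Schur positivity and Schur log-concavity}, Amer. J. Math. \textbf{129} (2007), 1611--1622.

\bibitem[LS08]{LS}
M.~Larsen and A.~Shalev, \emph{Characters of symmetric groups: sharp bounds and applications}, Invent. Math. \textbf{174} (2008), 645--687.

\bibitem[OTTT25]{OTT}
S.~Olesker-Taylor, L.~Teyssier and P.~Th\'evenin, \emph{Sharp character bounds and cutoff for symmetric groups}, arXiv:2503.12735.

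\bibitem[Roi96]{Roichman}
Y.~Roichman, \emph{Upper bound on the characters of the symmetric groups}, Invent. Math. \textbf{125} (1996), 451--485.

\bibitem[R\'S08]{RS}
A.~Rattan and P.~\'Sniady, \emph{Upper bound on the characters of the symmetric groups for balanced Young diagrams and a generalized Frobenius formula}, Adv. Math. \textbf{218} (2008), 673--695.

\bibitem[Sta03]{Stanley}
R.~P. Stanley, \emph{Irreducible symmetric group characters of rectangular shape}, S\'em. Lothar. Combin. \textbf{50} (2003/04), Art. B50d.

\bibitem[Tey25]{T25}
L.~Teyssier, \emph{Bounds on skew dimensions and characters of symmetric groups via thick hook decompositions}, arXiv:2508.06770.

\bibitem[Tey26]{T26}
L.~Teyssier, \emph{River ribbon tableaux and symmetric group characters}, arXiv:2610.18239.

\bibitem[VK81]{VK}
A.~M. Vershik and S.~V. Kerov, \emph{Asymptotic theory of characters of the symmetric group}, Funct. Anal. Appl. \textbf{15} (1981), 246--255.

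\end{thebibliography}

\end{document}
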